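\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A power saving for the KPZ equation]{Log-semi-convexity under shears, and a
power saving for the fluctuations of the KPZ equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, directed polymers, log-semi-convexity, superconcentration}

\begin{abstract}
Consider the KPZ equation on $\R^d$, driven by a noise that is white in time and
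smooth with finite range in space. Gaussian concentration bounds the variance of the
height at time $t$ by a multiple of $t$, and the true order is expected to be a
smaller power of $t$. We prove that the variance is at most $Ct^{1-2\eps}$, for a
universal $\eps>0$. The bound holds in every dimension, at every noise strength and
for every deterministic initial condition. It also holds for Brownian polymers in a
Poisson environment. It follows that the wandering exponent of these polymers is
strictly less than $3/4$. The proof combines a log-Hessian formula for Feynman-Kac
integrals with an induction on scales that is uniform in the boundary condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two goals. The first is to show that the fluctuation exponent of the
KPZ equation with a spatially smooth noise is strictly less than $1/2$, in every
dimension. The second is to draw from this some consequences for the paths of the
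associated directed polymer. We begin with the problem and its history, and then turn
to the result and the method.

\medskip

Let $\eta$ be a white noise on $\R\times\R^d$ and let $\rho\colon\R^d\to\R$ be smooth
with compact support. Put $V(t,x):=\int\rho(y-x)\,\eta(t,dy)$. The equation of Kardar,
Parisi and Zhang \cite{KPZ} is
\begin{equation}\label{eq:kpz}
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+V .
\end{equation}
We understand it in the Cole-Hopf sense: $h=\log Z$, where $Z$ solves the It\^o
equation $\partial_tZ=\frac12\Delta Z+VZ$. The initial condition $Z_0$ is a
deterministic, non-zero, non-negative measure whose heat evolution is finite.

Gaussian concentration gives $\Var h(t,x)\leq\|\rho\|_2^2\,t$. The variance is
predicted to grow like $t^{2\chi}$, with $\chi=1/3$ for $d=1$ and $\chi<1/2$ for all
$d$. Proving the strict inequality $\chi<1/2$ is a long-standing problem, which
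\eqref{eq:kpz} shares with directed polymers and first passage percolation.

\medskip

Two special situations are well understood. Some planar models are exactly solvable,
and for them the exponent $1/3$ is a theorem. This is the case for \eqref{eq:kpz} with
$d=1$ and space-time white noise \cite{BQS}, and for the log-gamma polymer \cite{Se}.
Next, if $d\geq3$ and the noise is weak, the polymer is diffusive and its free energy
has bounded fluctuations (see \cite{Co}).

Elsewhere progress has been slow. Kesten \cite{Ke} proved a linear variance bound for
first passage percolation. Benjamini, Kalai and Schramm \cite{BKS} gained a logarithm
by means of hypercontractivity. Bounds of order $t/\log t$ followed for directed
polymers \cite{AZ}, random Hamilton-Jacobi equations \cite{MN} and growing surfaces
\cite{Ch2}. Recently Basu, Sidoravicius and Sly \cite{BSS2} obtained a power saving
for a class of rotationally invariant first passage percolation models in the plane,
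building on their concentration estimates \cite{BSS1}. To our knowledge, no power
saving was known for \eqref{eq:kpz} at strong disorder in any dimension, nor for any
related model at strong disorder with two or more transversal directions.

\begin{thm}\label{thm:kpz}
There is a universal constant $\eps>0$ with the following property. For all $d$,
$\rho$ and $2\le p<\infty$, there exists $K=K(d,\rho,p)$ such that, for every initial
condition,
\[
\|h(t,x)-\E h(t,x)\|_p\leq K\,t^{\frac12-\eps},\qquad t\geq1,\ x\in\R^d .
\]
In particular $\Var h(t,x)\leq K^2t^{1-2\eps}$.
\end{thm}

Our starting point is the work of Gozlan, Li, Madiman, Roberto and Samson
\cite{GLMRS}. They compute the log-Hessian of a Feynman-Kac semi-group by using the
fact that a bridge is an affine function of its starting point. The outcome is a
covariance, which is non-negative, plus explicit terms. They then combine the resulting
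log-semi-convexity with a deviation bound, in order to improve on Markov's inequality.
We take the same two steps. One of their explicit terms involves the Hessian of the
potential along the bridge, and is far too large for a random potential. We remove it
by moving the potential together with the bridge. Let $T_\psi$ shift the noise at time
$r$ by $\psi(r)$, and let $F$ be the logarithm of a Feynman-Kac integral. The two
ingredients become:
\begin{itemize}
\item[(1)] \textbf{log-semi-convexity under shears:}
$\frac{d^2}{da^2}F(T_{a\psi}\eta)\geq-\int\psi'^2$.
\item[(2)] \textbf{deviation bounds:} suppose that the noise in a time slab of length
$\ell$ changes $F$ by at most about $\sigma$, and put $w=\sqrt{\ell\sigma}$. Then the
polymer is straight inside the slab, up to errors of order $w$. Moreover the slab can
be translated by a large multiple of $w$ at a cost $o(\sigma)$, provided the
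translation is undone over many neighbouring slabs.
\end{itemize}

These ingredients feed an induction on scales. The quantity we follow is the supremum
of the variance over \emph{all} boundary conditions, because this class is stable under
conditioning on the noise outside a slab. Cut the time interval into $n$ slabs. Using
(2), we show that the first level of the Hoeffding decomposition of $F$ is negligible
when $n$ is large. The Efron-Stein inequality can then be improved by a factor close to
$2$. A fixed gain at each scale yields a power of $t$.

Several ideas come from earlier work. Shear invariance is classical. Mejane \cite{Me}
and Comets and Yoshida \cite{CY} combined it with concentration to bound the wandering
exponent by $3/4$, and the first half of (2) is a version of their argument. Bakhtin
and Dow \cite{BD} used shears to prove differentiability of shape functions. The use of
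a random translation goes back to \cite{BKS}, and the plan of gaining a constant at
many scales is that of \cite{BSS2}. We have not seen elsewhere the induction over all
boundary conditions, or the treatment of the first Hoeffding level in
Section~\ref{sec:slab}.

\medskip

Section~\ref{sec:polymer} states the general result and reduces it to an estimate on
single slabs. Section~\ref{sec:shear} establishes (1) and (2).
Section~\ref{sec:slab} proves the estimate on single slabs.
Section~\ref{sec:cons} contains the proof of Theorem~\ref{thm:kpz} and two further
applications. The following table places the result among those recalled above.

\medskip
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Model & Dimension & Variance bound\\
\hline
Exactly solvable models \cite{BQS,Se} & $1+1$ & $t^{2/3}$\\
Lattice percolation and polymers \cite{BKS,AZ} & any & $t/\log t$\\
Rotationally invariant percolation \cite{BSS2} & plane & $t^{1-c}$\\
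KPZ equation, Brownian polymers (this paper) & any & $t^{1-2\eps}$\\
\hline
\end{tabular}
\end{center}
\medskip

The exponent $\eps$ that we obtain is very small, and far from the value $1/6$ expected
for $d=1$. The method uses shear invariance in an essential way, and we make no claim
about lattice models.

\section{Directed polymers with arbitrary end points}\label{sec:polymer}

In this section we state the main theorem in its general form. We deduce it from
Proposition~\ref{prop:level}, whose proof is postponed to Section~\ref{sec:slab}.

\subsection{Notation and setting}
From now on $\eta$ is either a white noise on $\R\times\R^d$, or a Poisson point
process with Lebesgue intensity. The function $\rho$ is bounded, Borel, and vanishes
outside the ball of radius $r_0$. The inverse temperature is included in $\rho$. For a
set of times $I$, let $\eta_I$ be the restriction of $\eta$ to $I\times\R^d$. For a
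continuous path $\gamma$, put
\[
H_I(\gamma)=H_I(\eta,\gamma):=\int_{I\times\R^d}\rho(x-\gamma_r)\,\eta(dr,dx).
\]
This is continuous in probability as a function of $\gamma$, and we fix a jointly
measurable version. Identities that hold almost surely for each $\gamma$ will be
integrated in $\gamma$ by Fubini's theorem.

Let $t>0$ and let $P_{x,y}$ be the law of the Brownian bridge from $x$ to $y$ on
$[0,t]$. A \emph{boundary condition} is a finite non-zero measure $\nu$ on
$\R^d\times\R^d$. With $H:=H_{[0,t]}$, define
\[
P_\nu:=\int P_{x,y}\,\nu(dx,dy),\qquad F_\nu:=\log\int e^{H}dP_\nu,\qquad
\mu_\nu:=e^{H-F_\nu}P_\nu .
\]
We usually drop the index $\nu$, and we write $\langle\cdot\rangle$ for the expectation
under the polymer measure $\mu$. The \emph{annealed path} is obtained by sampling
$\eta$, and then $\gamma$ from $\mu$. Norms $\|\cdot\|_p$ refer to all the randomness
involved. Since $\E e^{\pm H(\gamma)}$ is finite and does not depend on $\gamma$,
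Jensen's inequality gives $\E e^{\pm F}<\infty$. Set
\[
v(t):=\sup_\nu\Var F_\nu,\qquad s_p(t):=\sup_\nu\|F_\nu-\E F_\nu\|_p,\qquad s:=s_4 .
\]
The letter $C$ denotes universal constants, and $K$ denotes constants that may depend
on $d$, $\rho$ and $p$. Both may change from line to line.

\begin{thm}\label{thm:main}
There is a universal $\eps>0$ such that, for both types of noise and all
$2\leq p<\infty$,
\[
s_p(t)\leq K\,t^{\frac12-\eps},\qquad t\geq1 .
\]
\end{thm}

The heart of the matter is that a typical slab, taken alone, carries very little
information about $F$.

\begin{prop}\label{prop:level}
Let $m\geq2$ be an integer, $n=m^{15}$, $\ell\geq1$ and $I_j=[(j-1)\ell,j\ell]$. Put
\[
\kappa:=2r_0+3,\qquad\sigma:=s(\ell)+\kappa^2 .
\]
Then, for $t=n\ell$ and every boundary condition,
\[
\sum_{j=1}^n\Var\big(\E[F\,|\,\eta_{I_j}]\big)\leq C\,m^{-1/4}\,n\sigma^2 .
\]
\end{prop}

\subsection{Warm up: the linear bound}
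For an interval $I\subset[0,t]$, write $\Delta_IF:=F-\E[F\,|\,\eta_{I^c}]$.

\begin{lem}\label{lem:warm}
Let $2\le p<\infty$.
\begin{itemize}
\item[(i)] $\E[(\Delta_IF)^2\,|\,\eta_{I^c}]\leq v(|I|)$ and
$\|\Delta_IF\|_p\leq s_p(|I|)$.
\item[(ii)] $s_p$ is bounded on bounded intervals.
\item[(iii)] There is $C_p$, depending only on $p$, such that for all integers
$n\geq1$ and all $\ell>0$,
\begin{equation}\label{eq:ros}
s_p(n\ell)\leq C_p\big(\sqrt{n\,v(\ell)}+n^{1/p}s_p(\ell)\big).
\end{equation}
In particular $s(n\ell)\leq C\sqrt n\,s(\ell)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $I=[u,u']$. Under $P_\nu$, given the path outside $(u,u')$, the path on $I$ is
a Brownian bridge from $\gamma_u$ to $\gamma_{u'}$. Let $\nu'$ be the image of
$e^{H_{[0,t]\setminus I}}P_\nu$ under $\gamma\mapsto(\gamma_u,\gamma_{u'})$. Almost
surely $\nu'$ is a boundary condition, and it depends only on $\eta_{I^c}$. Moreover
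$F_\nu$ is the function $F_{\nu'}$ of the noise $\eta_I$. It remains to apply the
definitions of $v$ and $s_p$ conditionally on $\eta_{I^c}$.

(ii) In the Gaussian case, adding $f\in\mathbb L^2$ to $\eta$ changes every
$H(\gamma)$, and hence $F$, by at most $\sqrt t\,\|\rho\|_2\|f\|_2$. Gaussian
concentration gives the claim. In the Poisson case, adding a point at $(r,x)$ changes
$F$ by $D_{r,x}F=\log\langle e^{\rho(x-\gamma_r)}\rangle$. Therefore
\[
|DF|\leq\beta:=\|\rho\|_\infty,\qquad
\iint|D_{r,x}F|^2\,dr\,dx\leq\alpha^2:=e^{2\beta}\|\rho\|_2^2\,t .
\]
Under these two bounds, Wu's inequality \cite[Section 3]{Wu} states that
$\P(|F-\E F|\geq y)\leq2\exp\{-\frac y{2\beta}\log(1+\beta y/\alpha^2)\}$. This does
not involve $\nu$.

(iii) Let $I_j=[(j-1)\ell,j\ell]$, and let $\mathcal F_j$ be generated by
$\eta_{[0,j\ell]}$. The martingale differences of $F$ are
$d_j=\E[\Delta_{I_j}F\,|\,\mathcal F_j]$. By (i),
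$\E[d_j^2\,|\,\mathcal F_{j-1}]\leq v(\ell)$ and $\|d_j\|_p\leq s_p(\ell)$. We conclude
by the Burkholder-Rosenthal inequality \cite{Bu},
\[
\Big\|\sum d_j\Big\|_p\leq C_p\Big\|\Big(\sum\E[d_j^2\,|\,\mathcal F_{j-1}]\Big)^{1/2}
\Big\|_p+C_p\Big(\sum\|d_j\|_p^p\Big)^{1/p}.
\]
The last assertion follows from $v\leq s^2$.
\end{proof}

\subsection{The power saving}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m,n,\ell$ as in Proposition~\ref{prop:level}. Let $F-\E F=\sum_{A\neq\emptyset}F_A$
be the orthogonal Hoeffding decomposition with respect to the independent variables
$\eta_{I_1},\dots,\eta_{I_n}$ (see \cite{ES}). It satisfies
\[
\sum_j\|\Delta_{I_j}F\|_2^2=\sum_A|A|\,\|F_A\|_2^2,\qquad
\Var\big(\E[F\,|\,\eta_{I_j}]\big)=\|F_{\{j\}}\|_2^2 .
\]
Since $|A|/2\geq1$ unless $A$ is a singleton,
\[
\Var F\leq\frac12\sum_j\|\Delta_{I_j}F\|_2^2
+\frac12\sum_j\Var\big(\E[F\,|\,\eta_{I_j}]\big).
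\]
Lemma~\ref{lem:warm} and Proposition~\ref{prop:level} now give universal constants
$C_1,C_2$ such that
\begin{align*}
s(n\ell)^2&\leq C_1\big(n\,v(\ell)+\sqrt n\,s(\ell)^2\big),\\
v(n\ell)&\leq\frac n2\,v(\ell)+C_2\,m^{-1/4}\,n\big(s(\ell)^2+\kappa^4\big).
\end{align*}
Put $\Phi:=v+s^2/(4C_1)$. Fix $m$ so large that
$C_2m^{-1/4}+\frac14n^{-1/2}\leq\frac3{16C_1}$. This choice is universal, and it yields
\[
\Phi(n\ell)\leq\frac{3n}4\,\Phi(\ell)+C_2n\kappa^4,\qquad\ell\geq1 .
\]
Define $\eps$ by $n^{2\eps}=4/3$, so that $0<\eps<1/8$. Any $t\geq1$ can be written as
$t=n^k\ell$ with $1\leq\ell<n$. By iteration and Lemma~\ref{lem:warm}(ii),
\[
\Phi(t)\leq K(3n/4)^k\leq Kt^{1-2\eps}.
\]
This proves the theorem for $p\leq4$.

For $p>4$, choose an integer $N\geq2$ with $C_pN^{1/p}\leq\frac12N^{1/2-\eps}$, and put
$f(t):=s_p(t)/t^{1/2-\eps}$. By \eqref{eq:ros} and the bound on $v$ just obtained,
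$f(N\ell)\leq K+f(\ell)/2$ for $\ell\geq1$. As $f$ is bounded on $[1,N]$, it is bounded
on $[1,\infty)$.
\end{proof}

\section{Log-semi-convexity under shears}\label{sec:shear}

This section establishes the ingredients (1) and (2). A single spatial direction will
be enough. We denote by $e_1$ the first basis vector and by $\bar\gamma$ the first
coordinate of $\gamma$.

\subsection{Representation for the log-Hessian}
Let $\psi\colon[0,t]\to\R$ be continuous and piecewise linear. Let $T_\psi\eta$ be the
image of $\eta$ under $(r,x)\mapsto(r,x-\psi(r)e_1)$. The map $T_\psi$ acts separately
on disjoint time intervals, and preserves the law of the noise on each of them.
Moreover
\begin{equation}\label{eq:shear}
H_I(T_\psi\eta,\gamma)=H_I(\eta,\gamma+\psi e_1).
\end{equation}
Put
\[
\En(\psi):=\int_0^t\psi'(r)^2\,dr,\qquad Y_\psi:=\int_0^t\psi'(r)\,d\bar\gamma_r,\qquad
\Lambda(a):=\log\langle e^{aY_\psi}\rangle .
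\]

\begin{prop}[log-semi-convexity]\label{prop:hess}
Assume that $\psi(0)=\psi(t)=0$. For each $a\in\R$, almost surely,
\begin{equation}\label{eq:cm}
F(T_{a\psi}\eta)-F(\eta)=\Lambda(a)-\frac{a^2}2\En(\psi).
\end{equation}
The second derivative of the right hand side is
$\Var_a(Y_\psi)-\En(\psi)\geq-\En(\psi)$, where $\Var_a$ is the variance under
$e^{aY_\psi-\Lambda(a)}\mu$.
\end{prop}

\begin{proof}
By the Cameron-Martin theorem, the image of $P_{x,y}$ under
$\gamma\mapsto\gamma+a\psi e_1$ has density $\exp\{aY_\psi-a^2\En(\psi)/2\}$ with
respect to $P_{x,y}$. This density does not depend on $(x,y)$. Integrating against
$\nu$ and using \eqref{eq:shear} gives \eqref{eq:cm}. The last assertion is the formula
for the second derivative of a log-Laplace transform.
\end{proof}

\subsection{Deviation bounds}
For a real path $\zeta$ and an interval $I$, let $\dev_I(\zeta)$ be the uniform distance
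on $I$ between $\zeta$ and its chord, that is, the affine function that agrees with
$\zeta$ at both ends of $I$.

\begin{prop}\label{prop:dev}
Let $I\subset[0,t]$ be an interval and $\tau\geq\max(1,s(|I|))$. Let $\psi\not\equiv0$
vanish outside the interior of $I$. For every boundary condition, and with $\gamma$ the
annealed path:
\begin{itemize}
\item[(a)] $\|F\circ T_{a\psi}-F\|_4\leq4|a|\sqrt{\tau\En(\psi)}$ whenever
$|a|\leq\sqrt{\tau/\En(\psi)}$;
\item[(b)] $\|Y_\psi\|_4\leq6\sqrt{\tau\En(\psi)}$;
\item[(c)] $\|\dev_I(\bar\gamma)\|_4\leq C\sqrt{\tau|I|}$.
\end{itemize}
\end{prop}

\begin{proof}
The map $T_{a\psi}$ preserves the law of $\eta$ and leaves $\eta_{I^c}$ unchanged.
Hence, by Lemma~\ref{lem:warm}(i), for all $a$,
\begin{equation}\label{eq:crude}
\|F\circ T_{a\psi}-F\|_4=\|(\Delta_IF)\circ T_{a\psi}-\Delta_IF\|_4\leq2\tau .
\end{equation}
Put $b:=\sqrt{\tau/\En(\psi)}$ and $\Lambda^*:=\max(\Lambda(b),\Lambda(-b))$. By
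\eqref{eq:cm} and \eqref{eq:crude}, $\|\Lambda(\pm b)\|_4\leq5\tau/2$. Thus
$\|\Lambda^*\|_4\leq3\tau$.

(a) The function $\Lambda$ is convex and vanishes at $0$. So, for $|a|\leq b$, we have
$\Lambda(\pm a)\leq|a|\Lambda^*/b$ and $\Lambda(a)\geq-\Lambda(-a)$. Therefore
$|\Lambda(a)|\leq|a|\Lambda^*/b$. By \eqref{eq:cm}, the norm in (a) is at most
$3\tau|a|/b+\tau a^2/(2b^2)\leq4\tau|a|/b$.

(b) We have $\langle e^{b|Y_\psi|-\Lambda^*}\rangle\leq2$, and so
$\langle(b|Y_\psi|-\Lambda^*)_+^4\rangle\leq48$. It follows that
$b\|Y_\psi\|_4\leq3\tau+3\leq6\tau$.

(c) Let $J=[u,u']\subset I$, and let $\psi$ be the tent function of height $1$ on $J$.
Then $\En(\psi)=4/|J|$ and $Y_\psi=4\delta_J/|J|$, where
\[
\delta_J:=\bar\gamma_{(u+u')/2}-\tfrac12(\bar\gamma_u+\bar\gamma_{u'}).
\]
By (b), $\|\delta_J\|_4\leq3\sqrt{\tau|J|}$. Successive dyadic interpolations of the
continuous path $\bar\gamma$ give $\dev_I(\bar\gamma)\leq\sum_{k\geq0}\max_J|\delta_J|$,
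where $J$ runs over the $2^k$ dyadic subintervals of $I$ of generation $k$. Hence
\[
\|\dev_I(\bar\gamma)\|_4\leq\sum_{k\geq0}2^{k/4}\cdot3\sqrt{2^{-k}\tau|I|}
\leq C\sqrt{\tau|I|}.\qedhere
\]
\end{proof}

\section{The influence of a single slab}\label{sec:slab}

We now prove Proposition~\ref{prop:level}, and we keep its notation. Multiplying $\nu$
by a constant, we may assume that it is a probability measure. Write
$\eta_j:=\eta_{I_j}$ and $g_j(\eta_j):=\E[F\,|\,\eta_j]$, and put
\[
w:=\sqrt{\ell\sigma}\geq\kappa,\qquad L:=m^3,\qquad R:=m^{14}.
\]

\subsection{Replicas}
For each $j$, take a variable $a_j$ uniform on $[0,Lw]$ and a fresh copy of the noise.
All these objects are independent of each other and of $\eta$. Define a noise
$\eta^{(j)}$ as follows. On $I_j$ it equals $T_{a_j}\eta_j$, the translate of $\eta_j$
by the constant $a_j$. Outside $I_j$ it equals the $j$-th fresh copy. Given all of this,
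sample independently $\gamma$ from $\mu(\eta)$ and each $\gamma^{(j)}$ from
$\mu(\eta^{(j)})$. Set
\[
\xi:=\bar\gamma,\qquad\xi_j:=\bar\gamma^{(j)}+a_j .
\]
By \eqref{eq:shear}, the $j$-th replica uses the noise $\eta_j$ along the path
$\gamma^{(j)}+a_je_1$, whose first coordinate is $\xi_j$.

The path $\xi_j$ depends on $\eta$ only through $\eta_j$. Also, given $a_j$, the noise
$\eta^{(j)}$ has the law of $\eta$. Consequently:
\begin{equation}\label{eq:iid}
\xi_1,\dots,\xi_n\ \text{are independent, with common law }\pi ,
\end{equation}
where $\pi$ is the law of $\xi+a$, with $a$ uniform on $[0,Lw]$ and independent of
$\xi$. Of course the $\xi_j$ are not independent of $\xi$.

We say that two real paths $\zeta,\zeta'$ \emph{meet during} $J$ if
$|\zeta_r-\zeta'_r|\leq\kappa$ for some $r\in J$. Let $q_j$ be the probability that
$\xi$ and $\xi_j$ meet during $I_j$. Proposition~\ref{prop:level} rests on the next two
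lemmas, which are proved in the two subsections that follow.

\begin{lem}\label{lem:cov}
If $R<j\leq n-R$, then $\Var g_j\leq C\sigma^2\big(\sqrt{q_j}+1/m\big)$.
\end{lem}

\begin{lem}\label{lem:meet}
We have $\sum_{j=1}^nq_j\leq Cn\,m^{-1/2}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:level}]
For every $j$ we have $g_j-\E F=\E[\Delta_{I_j}F\,|\,\eta_j]$, so $\Var g_j\leq\sigma^2$.
We use this for the $2R=2n/m$ indices not covered by Lemma~\ref{lem:cov}. For the other
indices, the two lemmas and the Cauchy-Schwarz inequality give a total of at most
$C\sigma^2(nm^{-1/4}+n/m)$.
\end{proof}

\subsection{The covariance of two replicas}
We shall use Reimer's theorem \cite{Re}, conjectured by van den Berg and Kesten
\cite{BK}. It states that $\P(A\,\square\,B)\leq\P(A)\P(B)$ on any finite product
probability space. Here $A\,\square\,B$ is the set of outcomes for which there are two
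disjoint sets of coordinates whose values force $A$ and $B$ respectively. We need the
following form.

\begin{lem}\label{lem:bkr}
Let $(\omega_c)$ be finitely many independent random elements. Let $(A_i)$ and $(B_k)$
be finite families of events, such that $A_i$ depends only on $(\omega_c)_{c\in S_i}$
and $B_k$ only on $(\omega_c)_{c\in S'_k}$. Then
\[
\P\Big(\bigcup_{S_i\cap S'_k=\emptyset}A_i\cap B_k\Big)
\leq\P\Big(\bigcup_iA_i\Big)\,\P\Big(\bigcup_kB_k\Big).
\]
\end{lem}

\begin{proof}
The event on the left is contained in $(\bigcup A_i)\,\square\,(\bigcup B_k)$. This
settles the case where each $\omega_c$ takes finitely many values. In general,
approximate each $A_i$ in probability by events that depend on finitely valued functions
of the individual $\omega_c$, $c\in S_i$. Do the same for each $B_k$, and pass to the
limit.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cov}]
Put $X:=(\Delta_{I_j}F)(\eta)$ and $X':=(\Delta_{I_j}F)(\eta^{(j)})$. Given
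$(\eta_j,a_j)$, these variables are independent, with means $g_j(\eta_j)-\E F$ and
$g_j(T_{a_j}\eta_j)-\E F$. The two conditional means have the same law. Therefore
\begin{equation}\label{eq:split}
\Var g_j=\Cov(X,X')+\frac12\,\E\Big[\big(g_j(T_{a_j}\eta_j)-g_j(\eta_j)\big)^2\Big].
\end{equation}

\smallskip
\emph{Step 1: the cost of the translation.}
Let $I:=I_{j-R}\cup\dots\cup I_{j+R}$. Let $\psi$ be equal to $1$ on $I_j$, to $0$
outside $I$, and linear on the two remaining intervals. Then $\En(\psi)=2/(R\ell)$.
Since $T_{a\psi}$ preserves the law of the noise outside $I_j$,
\[
\E[F(T_{a\psi}\eta)\,|\,\eta_j]=g_j(T_a\eta_j).
\]
By Lemma~\ref{lem:warm}(iii), Proposition~\ref{prop:dev} applies to $I$ with
$\tau=C\sqrt R\,\sigma$, and we may take $C\geq2$. Then
$\sqrt{\tau/\En(\psi)}\geq R^{3/4}w\geq Lw$. By part (a) of that proposition, the last
term in \eqref{eq:split} is at most
\[
8(Lw)^2\tau\En(\psi)\leq CL^2R^{-1/2}\sigma^2=C\sigma^2/m .
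\]

\smallskip
\emph{Step 2: reduction to a maximum over paths.}
We use the classical Poisson representation of a Gibbs measure. Let
$\Pi=\{(\gamma_i,z_i)\}$ be a Poisson process with intensity $P_\nu(d\gamma)\,e^{-z}dz$,
$z\in\R$, independent of everything else. Given $\eta$, the points
$(\gamma_i,z_i+H(\gamma_i))$ form a Poisson process with intensity
$e^F\mu(d\gamma)\,e^{-z}dz$. Hence
\[
\max_i\big(z_i+H(\gamma_i)\big)=F+G ,
\]
where $G$ is a standard Gumbel variable independent of $\eta$. Moreover the maximizing
path has conditional law $\mu$. Do the same for $\eta^{(j)}$, with an independent
process $\Pi'=\{(\gamma'_k,z'_k)\}$, and call $G'$ the resulting Gumbel variable. We may
take $\gamma$ and $\gamma^{(j)}$ to be the two maximizing paths, since this does not
change $q_j$. The variables $W:=X+G$ and $W':=X'+G'$ satisfy
\[
\Cov(W,W')=\Cov(X,X'),\qquad\|W\|_4=\|W'\|_4\leq C\sigma .
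\]

\smallskip
\emph{Step 3: disjoint occurrence.}
We claim that, for all real $y,y'$,
\begin{equation}\label{eq:quadrant}
\Gamma(y,y'):=\P(W>y,\,W'>y')-\P(W>y)\,\P(W'>y')\leq q_j .
\end{equation}
Let $\mathcal H$ be generated by $\Pi$, $\Pi'$, $a_j$, and the restrictions of $\eta$
and $\eta^{(j)}$ to the complement of $I_j$. It is independent of $\eta_j$. There are
$\mathcal H$-measurable thresholds $c_i,c'_k$ such that $\{W>y\}=\bigcup_iA_i$ and
$\{W'>y'\}=\bigcup_kB_k$, with
\[
A_i:=\{H_{I_j}(\eta,\gamma_i)>c_i\},\qquad
B_k:=\{H_{I_j}(\eta,\gamma'_k+a_je_1)>c'_k\}.
\]
Call $(i,k)$ \emph{separated} if $\bar\gamma_i$ and $\bar\gamma'_k+a_j$ do not meet
during $I_j$. Let $E$ be the union of the events $A_i\cap B_k$ over separated pairs. If
$W>y$ and $W'>y'$, then either $E$ occurs or the pair of maximizers is not separated.
Thus
\[
\P(W>y,\,W'>y')\leq\P(E)+q_j .
\]

Condition on $\mathcal H$ and keep finitely many indices $i,k$. Cut $I_j$ into intervals
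$J$ so short that each of the paths kept oscillates by at most $1/2$ on each $J$. The
restrictions of $\eta$ to the cells $J\times[l,l+1)\times\R^{d-1}$, $l\in\mathbb Z$, are
independent. During $J$, the energy of a path involves only cells whose first spatial
coordinate stays within $r_0+3/2$ of that of the path at the start of $J$. Since
$\kappa=2r_0+3$, the events $A_i$ and $B_k$ of a separated pair depend on disjoint
finite sets of cells. Apply Lemma~\ref{lem:bkr}, and let the number of indices tend to
infinity. We obtain
\[
\P(E\,|\,\mathcal H)\leq\P(W>y\,|\,\mathcal H)\,\P(W'>y'\,|\,\mathcal H).
\]
The first factor is a function of $\Pi$ and $\eta_{I_j^c}$. The second is a function of
$\Pi'$, $a_j$ and the fresh noise. They are therefore independent, and
\eqref{eq:quadrant} follows by taking expectations.

\smallskip
\emph{Step 4: conclusion.}
As $\Gamma(y,y')$ is the covariance of two indicator functions, we also have
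\[
|\Gamma(y,y')|\leq\min\big(\P(|W|\geq|y|),\,\P(|W'|\geq|y'|)\big)
\leq\frac{C\sigma^4}{\max(|y|,|y'|)^4}.
\]
Hoeffding's covariance identity then gives
\[
\Cov(W,W')=\iint\Gamma(y,y')\,dy\,dy'
\leq\int_0^\infty8z\min\big(q_j,\,C\sigma^4z^{-4}\big)\,dz\leq C\sigma^2\sqrt{q_j}.
\]
Together with \eqref{eq:split} and Step 1, this proves the lemma.
\end{proof}

\subsection{Replicas rarely meet}
The difficulty in Lemma~\ref{lem:meet} is that a favourable spot in the slab $I_j$ may
attract both $\xi$ and $\xi_j$. We show that this cannot happen in many slabs. By
\eqref{eq:iid} the replicas occupy independent quantiles of $\pi$, while $\xi$ can only
meet those whose quantile is close to its own.

\begin{proof}[Proof of Lemma \ref{lem:meet}]
Group the slabs into $n/m$ \emph{windows} of $m$ consecutive slabs. Group the windows
into $n/m^2$ \emph{blocks} of $m$ consecutive windows. For a window $J$ and a continuous
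real path $\zeta$, put
\[
M_J(\zeta):=\pi\{\zeta':\zeta'\text{ meets }\zeta\text{ during }J\},\qquad
\alpha_J:=\E M_J(\xi)+\E M_J(\xi_1).
\]

\smallskip
\emph{Step 1: independent paths.}
We first prove that
\begin{equation}\label{eq:alpha}
\sum_J\alpha_J\leq Cn/m^2 .
\end{equation}
Let $\tilde\xi$ be a copy of $\xi$, let $a,a'$ be uniform on $[0,Lw]$, and take
$\xi,\tilde\xi,a,a'$ independent. Each of the two terms of $\alpha_J$ is the probability
that $|D_r-a|\leq\kappa$ for some $r\in J$. For the first term $D=\xi-\tilde\xi$, and
for the second $D=\xi+a'-\tilde\xi$. In both cases $D$ is independent of $a$.

Fix a block $B$. It has length $m^2\ell$, so Lemma~\ref{lem:warm}(iii) allows
$\tau=Cm\sigma$ in Proposition~\ref{prop:dev}(c). This gives
$\E\dev_B(D)\leq Cm^{3/2}w$. Let $c$ be the chord of $D$ on $B$. If $J\subset B$ and
$|D_r-a|\leq\kappa$ for some $r\in J$, then $a$ lies within $\dev_B(D)+\kappa$ of the
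interval $c(J)$. Since $c$ is affine, the $m$ intervals $c(J)$, $J\subset B$, overlap
only in Lebesgue null sets. Integrating first over $a$, we find
\[
\sum_{J\subset B}\P\big(\exists\,r\in J:\ |D_r-a|\leq\kappa\big)
\leq1+\frac{2m\,(\E\dev_B(D)+\kappa)}{Lw}\leq C .
\]
Summing over the blocks proves \eqref{eq:alpha}.

\smallskip
\emph{Step 2: quantiles.}
Fix a window $J$ with left end point $u$. Let $Q$ be the distribution function of
$\zeta_u$ under $\pi$. It is continuous, because $a$ has a density.

Suppose that two paths $\zeta,\zeta'$ meet at a time $r\in J$. Let $\zeta''$ be a
continuous path that lies between them at time $u$. Either $\zeta''$ touches one of them
during $[u,r]$, or it still lies between them at time $r$. In both cases it meets one of
them during $J$. Consequently
\begin{equation}\label{eq:quant}
|Q(\zeta_u)-Q(\zeta'_u)|\leq M_J(\zeta)+M_J(\zeta').
\end{equation}

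By \eqref{eq:iid}, the $m$ variables $U_j:=Q(\xi_j(u))$, for $I_j\subset J$, are
independent and uniform on $[0,1]$. Put $\theta:=m^{-1/2}$. By \eqref{eq:quant}, the
number of slabs $I_j\subset J$ during which $\xi$ meets $\xi_j$ is at most
\[
m\,\mathbf 1_{\{M_J(\xi)>\theta\}}+\sum_{I_j\subset J}\mathbf 1_{\{M_J(\xi_j)>\theta\}}
+\sup_{x\in[0,1]}\#\{j:|U_j-x|\leq2\theta\}.
\]
The supremum over $x$ is what removes the dependence between $\xi$ and the replicas. By
Markov's inequality, the first two terms have total expectation at most
$m\alpha_J/\theta$. The empirical distribution function of the $U_j$ is at expected
uniform distance at most $C/\sqrt m$ from the identity \cite{DKW}. So the third term has
expectation at most $4\theta m+C\sqrt m$. Altogether,
\[
\sum_{I_j\subset J}q_j\leq m^{3/2}\alpha_J+C\sqrt m .
\]
We sum over the $n/m$ windows and use \eqref{eq:alpha}. The result is
$\sum_jq_j\leq Cnm^{-1/2}$.
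\end{proof}

This completes the proof of Proposition~\ref{prop:level}, and hence that of
Theorem~\ref{thm:main}.

\section{Consequences}\label{sec:cons}

Throughout this section, $\eps$ is the constant of Theorem~\ref{thm:main}.

\subsection{The KPZ equation}

\begin{proof}[Proof of Theorem \ref{thm:kpz}]
Let $p_t$ be the kernel of $e^{t\Delta/2}$, and take
$\nu(dx',dy):=\delta_x(dx')\,p_t(x,y)\,Z_0(dy)$. This is a boundary condition, by the
assumption on $Z_0$. The Feynman-Kac formula (see \cite{BC,Co}) and the invariance of
$\eta$ under time reversal show that $h(t,x)$ has the law of
$F_\nu-\frac t2\|\rho\|_2^2$. Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{The wandering exponent}
The next statement improves, by a power of $t$, the upper bound $3/4$ on the wandering
exponent that goes back to \cite{Me,CY}.

\begin{cor}
Consider either type of noise, any $d$ and any $\rho$. Let $\gamma$ be the annealed
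polymer of length $t\geq1$, started at $0$ and with free end point. Then
\[
\Big\|\sup_{r\leq t}|\gamma_r|\Big\|_4\leq K\,t^{\frac34-\frac\eps2}.
\]
For an arbitrary boundary condition, the same bound holds for the uniform distance
between $\gamma$ and its chord on $[0,t]$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, Proposition~\ref{prop:dev} applies to $I=[0,t]$ with
$\tau=Kt^{1/2-\eps}$. Its proof is valid for each of the $d$ coordinates. Part (c) gives
the second assertion.

For the first one it remains to bound $\gamma_t$. Here $P_\nu$ is the Wiener measure,
so \eqref{eq:cm} also holds for $\psi(r)=r/t$. So does \eqref{eq:crude}, because
$F\circ T_{a\psi}$ has the law of $F$. The proof of part (b) uses only these two facts.
With $Y_\psi=\bar\gamma_t/t$ and $\En(\psi)=1/t$, it gives
$\|\bar\gamma_t\|_4\leq6\sqrt{\tau t}$.
\end{proof}

\subsection{Disorder chaos}
Chatterjee \cite{Ch1} showed that a sublinear variance is equivalent to sensitivity of
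the polymer to small perturbations of the noise. His argument turns
Theorem~\ref{thm:main} into chaos under polynomially small perturbations.

\begin{cor}
Let $\eta,\eta'$ be independent white noises and
$\eta^u:=e^{-u}\eta+\sqrt{1-e^{-2u}}\,\eta'$, where $u>0$. Given the noises, sample
$\gamma$ from $\mu(\eta)$ and $\gamma^u$ from $\mu(\eta^u)$ independently. Put
$\mathcal R(z):=\int\rho(x)\rho(x+z)\,dx$. Then, for every boundary condition and all
$t\geq1$,
\[
0\leq\frac1t\,\E\int_0^t\mathcal R(\gamma_r-\gamma^u_r)\,dr
\leq\frac{K\,t^{-2\eps}}{1-e^{-u}} .
\]
In particular the mean overlap tends to $0$ for $u=t^{-\eps}$.
\end{cor}

\begin{proof}
The Malliavin derivative of $F$ is $D_{r,x}F=\langle\rho(x-\gamma_r)\rangle$. Let $F_k$
be the component of $F$ in the $k$-th Wiener chaos. Then
\[
\E\int_0^t\mathcal R(\gamma_r-\gamma_r^u)\,dr
=\E\iint D_{r,x}F(\eta)\,D_{r,x}F(\eta^u)\,dr\,dx
=\sum_{k\geq1}k\,e^{-(k-1)u}\|F_k\|_2^2 .
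\]
Since $ke^{-(k-1)u}\leq\sum_{i\geq0}e^{-iu}$, the sum is at most $\Var F/(1-e^{-u})$.
We conclude by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
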